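# Bounded domains of holomorphy without corona

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a bounded domain of holomorphy $\Omega$ in $\mathbb C^n$ on which the corona theorem holds. That is, finitely many bounded holomorphic functions on $\Omega$ that are jointly bounded away from zero generate $H^\infty(\Omega)$. The solutions of the Bézout equation satisfy uniform bounds. The domain is balanced and may be taken arbitrarily close to the unit ball. The proof uses sampling and interpolation of polynomials on finite unions of lines to reduce the problem to Carleson's theorem on a countable family of discs.

## Introduction

Let $\Omega$ be a bounded domain in $\mathbb C^n$. The corona of $\Omega$ is the set of characters of $H^\infty(\Omega)$ that are not limits of point evaluations. It is empty precisely when the equation $f_1g_1+\dots+f_mg_m=1$ can be solved in $H^\infty(\Omega)$ for all $f_1,\dots,f_m\in H^\infty(\Omega)$ with $\inf\sum|f_j|>0$. Carleson proved in 1962 that the disc has no corona [Car].

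In several variables, the examples have pointed the other way. Domains of holomorphy with corona were found by Sibony [Sib] and, with smooth boundary in $\mathbb C^2$, by Fornæss and Sibony [FS]. Lárusson [Lár] obtained more from covering spaces of projective manifolds (see also [Bru]). He noted that no domain of holomorphy in $\mathbb C^n$, $n\ge2$, was known to be without corona, unbounded trivialities such as $\mathbb D\times\mathbb C$ aside. See [Kra] for a survey. The standard positive results give solutions in larger spaces, such as $H^p$ with $p<\infty$ [Ama], [Xin]. (The preprint [Pat] announces a solution for a class of domains including the ball. We do not use it, and the later paper [Xin] lists the ball as open.)

Our main result, Theorem 6.1, is that **for every $n\ge2$ there is a bounded domain of holomorphy in $\mathbb C^n$ without corona.** To our knowledge, these are the first such domains. Their boundaries are very irregular, and we make no claim about the ball.

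In [Lár], a curve that samples the functions on the ball acquires a corona. We use sampling in the opposite direction. To a ball we attach discs through the origin that protrude slightly, the shorter ones being more numerous. The high-frequency part of a bounded function is then small except near the rims of the discs, where Carleson's theorem applies. To get an open set, we must thicken the discs. This creates new boundary, which needs new discs, and so on. The main difficulty is to avoid losing a constant factor at each of the infinitely many generations.

In Section 1, we prove sampling and interpolation lemmas for polynomials on finite sets of lines. They are crude relatives of the density theorems of [Sei] and [BO], and use nets of peak polynomials in the manner of [RW]. What matters here is that the constants do not deteriorate when a disc is thickened.

In Section 2, we show that a polynomial of high frequency can be multiplied by a smooth function with a small error, and with no error on a sparse set of lines. The formal expansion we use is of a kind familiar from the theory of Toeplitz operators [BG]. The domain is constructed in Section 3.

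In Section 4, we give a rule for updating a solution of the Bézout equation without increasing a certain weighted norm. The idea of such an invariant family of balls comes from the proofs of Carleson's theorem by analytic multifunctions [BR], [Sło].

In Section 5, we apply the rule on all the discs and obtain an approximate division theorem. The corona theorem follows in Section 6. The only substantial results we quote are Carleson's theorem and Hörmander's $L^2$ estimate.

## 1. Sampling and interpolation

Let $n\ge2$. A *line* is a complex line through the origin of $\mathbb C^n$, and $\mathbb P$ is the space of lines. We write $\mathbb B$ for the open unit ball and $\|\cdot\|_E$ for the supremum norm on $E$. The *spectrum* of a function on a balanced set is the set of degrees of its nonzero homogeneous components. If $E$ is balanced, $t\ge0$, and $p$ is a polynomial with spectrum in $[l_1,l_2]$, then the maximum principle on lines gives
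$$\|p\|_{e^{-t}E}\le e^{-l_1t}\|p\|_E,\qquad \|p\|_{e^{t}E}\le e^{l_2t}\|p\|_E.\tag{1}$$

A *gauge* is a finite sum $u=\sum\sigma_j\log|z|_j$, where the $|\cdot|_j$ are hermitian norms, $\sigma_j>0$, and $\sum\sigma_j=1$. Its *body* is the compact balanced set $D=\{u\le0\}$. If $\theta_j$ is the angle between two lines with respect to $|\cdot|_j$, then
$$d^2=\sum\sigma_j\sin^2\theta_j$$
defines a distance on $\mathbb P$. For $v\in\partial D$, let $\ell_j(z)=\langle z,v\rangle_j/|v|_j^2$ and $F_v=\prod\ell_j^{\sigma_j}$. The function $F_v$ is holomorphic and homogeneous of degree $1$ on a cone about $v$, with $F_v(v)=1$, and
$$u-\log|F_v|=-\sum\sigma_j\log\cos\theta_j(\cdot,v)\ge \tfrac12 d(\cdot,v)^2.\tag{2}$$

In this section and the next, the following data are given.

1. A gauge $u_0$ with distance $d_0$, and a line $Q$.
2. Linear coordinates $(z_1,z')$ with $Q=\{z'=0\}$, in which the metric underlying $d_0$ is euclidean at $Q$ in terms of $w=z'/z_1$.
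3. Parameters $0<\sigma\le\frac12$ and $0<r\le1$, and the norm $|z|_*=\gamma(r^2|z_1|^2+|z'|^2)^{1/2}$. The constant $\gamma$ is fixed so that $\psi=|z|_*e^{-u_0}<1$ when $r=1$.
4. The gauge $u=u_0+\sigma\log\psi=(1-\sigma)u_0+\sigma\log|z|_*$, with body $D$ and distance $d$.

Thus $d^2=(1-\sigma)d_0^2+\sigma d_*^2$, where $d_*=\sin\theta_*$.

Until the end of Section 3, constants $C$ are *absolute*, meaning that they depend only on $n$. Constants $C',c'$, and the meaning of "$K$ is large", may depend on $u_0$ and $Q$, but **never on $\sigma$ or $r$**.

Let $\tau=(r^2+|w|^2)^{1/2}$. Fix a small ball $W$ about $w=0$ on which $d_0$ is within a factor $2$ of the euclidean distance and $\psi/\tau$ varies by at most a factor $2$. Outside $\frac12W$, the function $\psi$ is bounded below and has bounded derivatives, uniformly in $r$. Since $d_*(w,\tilde w)\ge r|w-\tilde w|/(\tau(w)\tau(\tilde w))$, we have
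$$|w-\tilde w|\le(1+\sqrt{K\sigma})\,d_*(w,\tilde w)\,\tau(w)\qquad\text{if } |\tilde w|\le r\sqrt{K\sigma}.\tag{3}$$

Let $\kappa>0$ be a small absolute constant, determined in the next proof. Let $A_K$ be the complement in $\mathbb P$ of the shell
$$r\sqrt{K\sigma}<|w|<\kappa/(2\sqrt K).$$
A subset of $A_K$ is *$K$-sparse* if its mutual distances are at least $\kappa/(2\sqrt K)$. It is a *$K$-net* if it contains $Q$ and is maximal among the subsets of $A_K$ with mutual distances at least $\kappa/\sqrt K$.

**1.1. Lemma.** *Let $K$ be large and $\Lambda$ be a $K$-net. Every polynomial $p$ of degree at most $4K$ satisfies*
$$\|p\|_D\le C\max_{v\in\Lambda}\|p\|_{D\cap v}.$$

*Proof.* Say $\|p\|_D=1$. We first find $\xi\in\partial D$ outside the shell $r\sqrt{K\sigma}<|w|<1/\sqrt K$ with $|p(\xi)|\ge e^{-20}$.

Consider the annulus $w=tw_0$, $|w_0|=1$, in this shell. Over it, (2) applied to $u_0$ at $Q$ and the inequality $\sigma\log(\tau/|w|)\le1/(2K)$ give
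$$0\le u-\log|F|\le5/K,\qquad F=F_Q^{1-\sigma}(\gamma z_1t)^\sigma.$$
Here $F_Q$ is formed with $u_0$. The function $F$ is multivalued and holomorphic, with single-valued modulus. So the maximum of $|p|$ on the circle $|F|=1$ over $t$ is subharmonic in $t$. The maximum principle on the annulus and (1) yield $\xi$.

Let $c=3\sqrt\kappa$. We claim that there are $v\in\Lambda$ and a vector $y$ with $\xi+y\in v$ such that
$$Kd(\xi,v)^2\le c^2,\qquad |y|_j\le c|\xi|_j\ \text{ for every norm occurring in } u.$$
By maximality, some $v\in\Lambda$ has $d(\xi,v)<\kappa/\sqrt K$. If $\xi\notin\frac12W$, the claim is clear for large $K$. Otherwise take $y=\xi_1(0,w_v-w_\xi)$. The norms in $u_0$ cause no difficulty for large $K$, and for $|\cdot|_*$ we need $|w_v-w_\xi|\le c\,\tau(\xi)$.

If $K|w_\xi|^2\ge\kappa$, this follows from $|w_v-w_\xi|\le3\kappa/\sqrt K$. If not, then $|w_\xi|\le r\sqrt{K\sigma}$, and there are two cases. When $K\sigma\ge\kappa$, (3) gives $|w_v-w_\xi|\le2\sqrt\kappa\,\tau(v)$, which suffices. When $K\sigma<\kappa$, we take $v=Q$ instead, and note that $|w_\xi|\le r\sqrt\kappa$ and $Kd(\xi,Q)^2\le5\kappa$. This proves the claim.

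For $|t|\le1/(4c)$, let $z(t)=(\xi+ty)/F_\xi(\xi+ty)$, where we use principal branches. We have $\tan\theta_j(z(t),\xi)\le2|t|\sin\theta_j(v,\xi)$, so (2) gives
$$0\le u(z(t))\le2|t|^2d(\xi,v)^2\le1/(8K).$$
Hence $|p(z(t))|\le2$, and $|p(z(1))|\ge e^{-20}-16c$ by the Schwarz lemma. Also $|p(z(1))|\le2\|p\|_{D\cap v}$. We choose $\kappa$ so that $32c\le e^{-20}$. $\square$

**1.2. Lemma.** *There is an absolute integer $a\ge1$ with the following property. Let $K$ be large, $\Lambda$ be $K$-sparse, and $l\ge2^aK$. Represent each line in $\Lambda$ by a point $v\in\partial D$. Then there are homogeneous polynomials $\Pi_{v,l}$ of degree $l$, with $\Pi_{v,l}(v)=1$ and $\Pi_{v,l}=0$ on the other lines in $\Lambda$, such that*
$$\sum_v|\Pi_{v,l}|\le Ce^{lu}.$$

*Proof.* Write $d=d(z,v)$. We claim that for all $z$,
$$\frac{\psi(z)}{\psi(v)}\le C(1+Kd^2)\ \text{ if } |w_v|\ge\frac{\kappa}{2\sqrt K},\qquad \frac{\psi(v)}{\psi(z)}\le C(1+Kd^2)\ \text{ otherwise.}\tag{4}$$
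For $z,v\in W$, use $|\tau(z)-\tau(v)|\le|w_z-w_v|$, together with (3) in the second case. Suppose that $z$ or $v$ is outside $W$. If $d\le c'$, both are outside $\frac12W$ and the ratio is at most $2$. If $d\ge c'$, the ratio is at most $C'\sqrt K\le Kd^2$. This proves (4).

Let $m=\lceil l\sigma\rceil$ in the first case of (4), and $m=\lfloor l\sigma\rfloor$ in the second. Write $u_0=\sum\sigma_j\log|z|_j$. Choose integers $m_j\ge0$ with sum $l-m$ and $|m_j-(l-m)\sigma_j|\le1$, and put $P_v=\ell_*^m\prod\ell_j^{m_j}$. Then $P_v(v)=1$, and for $z\in\partial D$,
$$|P_v(z)|=\Big(\frac{\psi(z)}{\psi(v)}\Big)^{m-l\sigma}\ \prod_j\Big(\frac{|z|_j}{|v|_j}\Big)^{m_j-(l-m)\sigma_j}\ \cos^m\theta_*\prod_j\cos^{m_j}\theta_j .$$
The exponents in the middle product add up to zero, so that product is at most $e^{C'd}$. The cosines contribute at most $C\exp(-ld^2/2+C'd)$. For large $K$ we get
$$|P_v(z)|\le C(1+Kd^2)e^{-ld^2/4}.$$

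For small $t$ and all $R\ge1$, a $d_0$-ball of radius $Rt$ is covered by $CR^{2n}$ sets of diameter $t$. For $Rt\le c'$ this is a euclidean estimate. For $Rt\ge c'$, all of $\mathbb P$ is covered by $C't^{2-2n}\le R^{2n}$ such sets. The same covering estimate holds for $d_*$ and all $t$, since $(\mathbb P,d_*)$ is isometric to a fixed space. Hence a $d$-ball of radius $R/\sqrt K$ contains at most $CR^{4n}$ lines of $\Lambda$.

It follows that $\sum_v|P_v|\le C$ on $\partial D$. It also follows that $\sum_{v\ne v'}|P_v(v')|\le\frac12$ for each $v'\in\Lambda$, if $a$ is large enough. So the matrix $(P_v(v'))$ has an inverse of norm at most $2$ on $\ell^\infty(\Lambda)$, and the lemma follows. $\square$

## 2. Multiplication by smooth functions

We recall that if $\varphi$ is smooth with compact support, then the Fourier multiplier $\varphi(l/K)$ on the circle is convolution with a kernel of $L^1$ norm $O(1)$ and first absolute moment $O(1/K)$. It is therefore bounded in the supremum norm on every balanced set. Its commutator with an $L$-Lipschitz function has norm $O(L/K)$ on $L^\infty$ of the circle.

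A *symbol* is a smooth function on $\mathbb C^n\setminus\{0\}$ which is a finite sum of $\mathbb C^*$-homogeneous functions of integer degrees, and is holomorphic on a cone about $Q$. Primed constants, and the meaning of "large", may now depend on the symbol too.

**2.1. Theorem.** *Let $\chi$ be a symbol, $K$ be a large power of $2$, and $\Lambda$ be $2^{-a-3}K$-sparse. If $p$ is a polynomial with spectrum in $[K/2,2K]$, then there is a polynomial $q$ with spectrum in $[K/4,4K]$ such that $q=\chi p$ on the lines in $\Lambda$ and*
$$\|q-\chi p\|_{\partial D}\le C'K^{-1/2}\|p\|_D.$$

*Proof.* Say $\|p\|_D=1$. We first make $\chi p$ almost holomorphic. For this step we may assume that $\chi$ is supported over an affine chart, by a partition of unity on $\mathbb P$ which is constant near $Q$.

In this chart write $z=\zeta(1,w)$, $u=\log|\zeta|+\phi(w)$, and $\eta_j=2\,\partial\phi/\partial w_j$. As $\phi$ is strictly plurisubharmonic, there are unique $(0,1)$ vector fields $X_j$ in the variables $w$ with $X_j\eta_i=\delta_{ij}$. They commute, because their brackets annihilate all the $\eta_i$. Let $\mathcal E=\zeta\,\partial/\partial\zeta$, and for a multi-index $\mu$ set
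$$\chi_\mu=X^\mu\chi,\qquad p_\mu(\zeta,w)=\partial_t^\mu\big[(\mathcal E^{-|\mu|}p)(\zeta e^{-\eta(w)\cdot t},\,w+t)\big]_{t=0}.$$
Then
$$\bar\partial\chi_\mu=\sum_j\chi_{\mu+e_j}\bar\partial\eta_j,\qquad \bar\partial p_\mu=-\sum_j\mu_j\,p_{\mu-e_j}\bar\partial\eta_j.$$
Consequently
$$q_0=\sum_{|\mu|\le2n+2}\frac{\chi_\mu p_\mu}{\mu!}\qquad\text{satisfies}\qquad \bar\partial q_0=\sum_{|\mu|=2n+2}\frac{p_\mu\,\bar\partial\chi_\mu}{\mu!}.$$

Near the support of $\bar\partial\chi$, the derivatives of $\phi$ and the inverse of its Levi form are bounded independently of $\sigma$ and $r$. There,
$$u(\zeta e^{-\eta\cdot t},w+t)\le u(\zeta,w)+C'|t|^2.$$
Also $\|\mathcal E^{-j}p\|_D\le CK^{-j}$ for $j\le2n+2$, by the remark on multipliers. Cauchy's estimate on $|t|\le K^{-1/2}$ and (1) give $|p_\mu|\le C'K^{-|\mu|/2}$ on this part of $\partial D$. Summing over the charts, we obtain $q_0$, equal to $\chi p$ on a fixed cone about $Q$, with
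$$|q_0-\chi p|\le C'K^{-1/2},\qquad|\bar\partial q_0|\le C'K^{-n-1}\qquad\text{on }\partial D.$$
It is a sum of homogeneous functions with degrees in $[K/4,4K]$.

Next we correct the values on $\Lambda$. For $v$ as in Lemma 1.2, the polynomial
$$h_v(\zeta)=\zeta^{-K/8}(q_0-\chi p)(\zeta v)$$
vanishes to order $K/8$ at $0$. It is zero if $v$ is in the cone just mentioned. For the other $v$, let $\vartheta_v$ be a cutoff on $\mathbb P$ of fixed small radius about $v$, equal to $1$ within half that radius. We take the radius so small that the support stays away from $Q$ and $F_v$ is defined on it. Put
$$q_1=q_0-\sum_v\vartheta_v\,\Pi_{v,K/8}\;h_v\circ F_v.$$
Then $q_1=\chi p$ on the lines in $\Lambda$. By (2), $|F_v|\le1$ on $\partial D$, and $|F_v|\le e^{-c'}$ where $\bar\partial\vartheta_v\ne0$. So $q_1$ satisfies the same estimates as $q_0$, and is holomorphic on a fixed cone about $Q$.

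The component of $q_1$ of degree $l$ is a smooth section $q_{1,l}$ of $\mathcal O(l)$ on $\mathbb P$. The function $lu+(n-1)\log\psi$ is plurisubharmonic, and the Fubini–Study metric has positive Ricci curvature. Hörmander's estimate [Dem] therefore gives a section $U_l$ with $\bar\partial U_l=\bar\partial q_{1,l}$ and
$$\int_{\mathbb P}|U_l|^2e^{-2lu}\psi^{2-2n}\le C\int_{\mathbb P}|\bar\partial q_{1,l}|^2e^{-2lu}\psi^{2-2n}\le C'K^{-2n-2}.$$
On the ball of radius $\rho=c'\psi(z)/l$ about any $z\in\mathbb P$, the functions $l\phi$ and $\log\psi$ have bounded oscillation, since $|\nabla\phi|+|\nabla\log\psi|\le C'/\psi$. The standard estimate
$$|U(z)|\le C\big(\rho^{1-n}\|U\|_{L^2}+\rho\sup|\bar\partial U|\big)$$
on that ball gives $|U_l|\le C'K^{-2}e^{lu}$. By Lemma 1.2, the polynomial
$$q=q_1-\sum_l\Big(U_l-\sum_vU_l(v)\Pi_{v,l}\Big)$$
has the required properties. $\square$

## 3. Construction of the domain

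With $a$ as in Lemma 1.2, set
$$\alpha=2^{-a-13},\qquad b=a+18,\qquad \epsilon_k=\alpha k2^{-k},\qquad\eta_i=2^{-i}.$$
Let $\mathcal P_k$ be the space of polynomials with spectrum in $[2^{k-2},2^{k+2}]$.

A *spike* is a closed disc $\{\zeta v:|\zeta|\le1\}$, which we also denote by $v$. Its *rim* is its boundary circle. Each of our spikes will have an integer *level*, and $V_k$ will be the union of those of level at most $k$. A spike is *old at $k$* if its level is at most $k-b$, and *recent at $k$* if its level is in $(k-b,k]$.

**3.1. Theorem.** *Let $1<R_0<2$. There is a balanced domain of holomorphy $\Omega\subset R_0\mathbb B$ with polynomially convex closure, exhausted by bodies $\overline{\mathbb B}=D_0\subset D_1\subset\cdots$. There is also a family of spikes, finitely many of each level, contained in $\Omega$ apart from their rims. Finally, there are spikes $Q_i$, numbers $0<\rho_i<1\le L_i$, and integers $M_i,N_i$ with $M_i+b<N_i<M_{i+1}$, such that the following hold for $i\ge2$.*

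*(a) A polynomial $p$ of degree at most $2^{M_i+2}$ has Lipschitz constant at most $L_i\|p\|_{\mathbb B}$ on $3\mathbb B$. Moreover, $L_i2^{-N_i}\le\eta_i$ and $\sum_{k>M_i}e^{-\alpha k}\le\eta_i$.*

*(b) A spike of level $k\le N_{i+1}$ lies in $e^{\epsilon_k}D_i$.*

*(c) Every point of $E_i=e^{\epsilon_{N_i}}D_i$ is within distance $\eta_i/L_i$ of $D_{i-1}\cup\rho_iQ_i$. The level of $Q_i$ is at most $M_i-b$, and $\rho_i^{2^{M_i}}\le\eta_i$.*

*(d) If $k>M_i$ and $p\in\mathcal P_k$, then $|p|\le e^{-\alpha k}\|p\|_{V_k}$ on $e^{\epsilon_k}D_i$.*

*(e) Let $N_i<k\le N_{i+1}$. Suppose that on each spike old at $k$ we are given the restriction of an element of $\mathcal P_k$, bounded by $1$. Then some $q\in\mathcal P_k$ has all these restrictions and is bounded by $\eta_i$ on the recent spikes.*

*(f) Let $N_i<k\le N_{i+1}$. Let $p$ be a polynomial with spectrum in $[2^{k-1},2^{k+1}]$, and let $\chi$ be $L_i$-Lipschitz on $3\mathbb B$ with $|\chi|\le1$. Then some $q\in\mathcal P_k$ vanishes on the spikes old at $k$ and satisfies $|q-\chi p|\le\eta_i\|p\|_\Omega$ on the rims of the recent ones.*

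*Proof.* We proceed level by level, with one gauge in force at each level. Let $\Lambda_k$ be the set of lines of the spikes of level at most $k$. We start at a large level $k_0$, with the gauge $\log|z|$ and a single spike $v$ with $\log|v|=\epsilon_{k_0}$.

*Moves.* From time to time, after some level $k^*$, we make a *move*. It replaces the current gauge $u_0$ by the gauge $u$ of Section 1, where $Q$ is the line of an existing spike and $r=e^{-\omega/\sigma}$. Here $\omega>0$ is less than the value of $u_0$ on the rim of that spike. In every move, $\omega$ is given first, then $k^*$ is taken large, and last $\sigma$ is taken small. We have
$$u_0-\omega-C'\sigma\le u<u_0,\qquad u\le u_0-\omega\ \text{ on } Q.\tag{5}$$
As $\sigma\to0$, $u$ tends to $u_0$ locally uniformly off $Q$. So if $D$ is the body of $u_0$, the new body contains $D\cup e^\omega(D\cap Q)$ and converges to it in the Hausdorff distance.

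At each level $k>k^*$, up to the next move, we extend $\Lambda_{k-1}$ to a $2^{k+6}$-net $\Lambda_k$. On each new line we place a spike $v$ of level $k$ with $u(v)=\epsilon_k$.

We take $k^*-b$ larger than the level of the preceding move and the level of the spike on $Q$. We also require that the lemmas of Section 1 apply to all $K\ge2^{k^*-b}$. For $k^*-b\le k\le k^*$, the set $\Lambda_k$ contains $Q$ and has mutual $d_0$-distances at least $\kappa2^{-(k+6)/2}$. Hence it lies in $A_{2^{k+6}}$. Since $d\ge d_0/\sqrt2$, the extensions to nets are possible, and $\Lambda_k$ is $2^{k+6}$-sparse for $u$ from level $k^*-b$ up to the next move.

We maintain the following inequality, where $u$ is the gauge at level $k$ and $v$ is a spike of level $k(v)\le k$:
$$\tfrac34\,\epsilon_{\max\{k(v),\,k-b\}}<u(v)\le\epsilon_{k(v)}.\tag{6}$$
It survives a move if $k^*$ is large (for the spike on $Q$) and $\sigma$ is small (for all of the finitely many spikes).

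*Polynomial convexity.* Just before a move, the set $H=D\cup V_{k^*}$ is polynomially convex. Indeed, let $z\notin H$. Take the forms $\ell_j$ at a point of $\partial D$ on the line through $z$. The products $\prod\ell_j^{m_j}$ of degree $l$, with $|m_j-l\sigma_j|\le1$, are bounded on $D$ independently of $l$. Multiply them by a fixed homogeneous polynomial which is nonzero at $z$ and vanishes on all lines in $\Lambda_{k^*}$ not containing $z$. For large $l$, the result separates $z$ from $H$.

Choose a compact polynomially convex neighbourhood $U$ of $H$, within distance $1/k^*$ of $H$, and take $\sigma$ so small that the new body lies in the interior of $U$. The set $H$ of the next move then lies in the interior of $e^{\epsilon_{k^*}}U$, and we choose the next $U$ inside that set.

Let $\Omega$ be the union of all the bodies. By (5), it is an increasing union of balanced pseudoconvex domains, hence a domain of holomorphy. For each move, $\Omega$ lies in the polynomially convex set
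$$\exp\Big(\sum_{k\ge k^*}\epsilon_k\Big)U.$$
So $\Omega\subset R_0\mathbb B$ if $k_0$ is large. We will arrange that the spikes lie in $\overline\Omega$. The displayed sets then converge to $\overline\Omega$, which is therefore polynomially convex.

*Stages.* The moves are grouped into stages. Stage $i$ begins with the body $D_{i-1}$. Choose an existing spike $Q_i$, in such a way that every spike is eventually chosen infinitely often. Let $\lambda>0$ be the value of the current gauge on its rim, and set $\rho_i=e^{-\lambda/3}$. Choose $M_i$ large, more than $6$ levels after the last move. Then choose $L_i$ as in (a), and then a large integer $P$.

Stage $i$ consists of $P$ moves along $Q_i$ with $\omega=\lambda/(2P)$. The first is made after a level which we call $N_i$, and the last produces $D_i$.

If the numbers $\sigma$ are small, the gauge on the rim of $Q_i$ ends up between $\lambda/3$ and $\lambda/2$. Thus every spike lies in $\Omega$ apart from its rim. Property (b) is immediate. Properties (a) and (c) hold if $M_i,N_i$ are large and the numbers $\sigma$ are small. By finite-dimensionality, we may also require of each move that
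$$\|p\|_{\text{new body}}\le2^{1/P}\max\{\|p\|_{\text{old body}},\ \|p\|_{\rho_iQ_i}\}\qquad\text{if }\deg p\le2^{k^*+8}.\tag{7}$$

*Proof of (d).* Say $\|p\|_{V_k}=1$, and let $D$ be the body at level $k-6$. By (1) and (6), on the intersection of $D$ with each line of $\Lambda_{k-6}$ we have
$$|p|\le\exp(-\tfrac34\epsilon_{k-6}2^{k-2})\le Ce^{-12\alpha k}.$$
By Lemma 1.1, $\|p\|_D\le Ce^{-12\alpha k}$. Either $D$ contains $D_i$, or $D_i$ arises from $D$ by moves of stage $i$ to which (7) applies. In both cases,
$$\|p\|_{D_i}\le2\max\{Ce^{-12\alpha k},\ \rho_i^{2^{k-2}}\}.$$
Passing to $e^{\epsilon_k}D_i$ costs a factor $e^{4\alpha k}$. This gives (d) if $M_i$ is large.

*Proof of (e).* Let $u$ be the gauge at level $k$, and let $\sum_lc_{v,l}\zeta^l$ be the polynomial given on $v$, so $|c_{v,l}|\le1$. Apply Lemma 1.2 to $\Lambda_{k-b}$, with the representatives $e^{-u(v)}v$, and take
$$q=\sum_{v,l}c_{v,l}\,e^{-lu(v)}\Pi_{v,l}.$$
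By (6), on the recent spikes,
$$|q|\le C2^k\exp\big(-2^{k-2}(\tfrac34\epsilon_{k-b}-\epsilon_{k-b+1})\big)\le C2^ke^{-2k}.\tag{8}$$

*Proof of (f).* Let $u_0\mapsto u$ be the last move before level $k$. It belongs to stage $i$. Take Fejér means of $\chi$ along the circles in $\{u_0=0\}$, and approximate each homogeneous component by a smooth one that is holomorphic near $Q$. This gives a symbol $\chi'$ with $|\chi'-\chi|\le\eta_i/3$ on $\{u_0=0\}$. Its components are bounded by $2$ there, and their degrees are bounded in terms of $L_i/\eta_i$ alone.

Hence $P$ can be chosen, before any move of the stage is made, so that $|\chi'-\chi|\le\eta_i/2$ on $\{0\le u_0\le2\omega\}$. By the Arzelà–Ascoli theorem, for each move finitely many symbols serve for all $\chi$, with error $2\eta_i/3$. By (5) and (6), the set $\{0\le u_0\le2\omega\}$ contains the rims of the recent spikes if $k^*$ is large and $\sigma$ is small.

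Say $\|p\|_\Omega=1$. Apply Theorem 2.1 to $\chi'$, with $K=2^k$ and $\Lambda=\Lambda_{k-a-9}$. The error $q-\chi'p$ vanishes on the lines in $\Lambda$. By (1) and (6), on the other recent spikes it is at most
$$C'2^{-k/2}\exp(2^{k+2}\epsilon_{k-a-9})\le C'2^{-k/2}e^{k/4}.$$
On the old spikes, $q=\chi'p$ is bounded by $C'$. By (8), we can make $q$ vanish there at a cost of $C'2^ke^{-2k}$ on the recent spikes. Both errors tend to $0$ as $k\to\infty$, uniformly in $\sigma$ and $r$. So (f) holds if $k^*$ is large in every move. $\square$

## 4. An invariant inequality

Fix $m\ge1$ and $0<\delta<1$, and write $f\cdot g=\sum f_jg_j$. Carleson's theorem [Car] provides a constant $C_0=C_0(m,\delta)$ such that for every holomorphic $f:\mathbb D\to\mathbb C^m$ with $\delta\le|f|\le1$, there is a holomorphic $y:\mathbb D\to\mathbb C^m$ with $f\cdot y=1$ and $|y|\le C_0$.

We will study the equation $f\cdot g=h$ pointwise. A *state* is a point $s=(x,g)$, where $x=(f,h)\in\mathbb C^m\times\mathbb C$ and $g\in\mathbb C^m$. Put
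$$\Theta(s)=f\cdot g-h,\qquad\beta(s)=|g|^2e^{-A|x|^2},\qquad A=2+8\delta^{-2}.$$
A state is *admissible* if $|f|\ge\delta/2$, $|x|\le2$, and $|\Theta|\le1$. Let $J=2^{b+2}$.

The next proposition tells us how to change $g$ when $x$ receives an increment $t=(t',t'')\in\mathbb C^m\times\mathbb C$. Carleson's solution enters only at order $J$ in $t$.

**4.1. Proposition.** *There are a constant $B\ge C_0^2$ and polynomials*
$$G_s(t)=g+\sum_{|\mu|\ge1}G_\mu(s)t^\mu\in\mathbb C^m,\qquad R_s(t)=\sum_{|\mu|\ge J}R_\mu(s)t^\mu\in\mathbb C,$$
*of bounded degree, with coefficients locally Lipschitz on $\{f\ne0\}$, such that the following hold.*

1. $(f+t')\cdot G_s(t)+R_s(t)-(h+t'')=\Theta(s)$.
2. *If $s$ is admissible, $|t|\le4$, and $y\in\mathbb C^m$ has $|y|\le C_0$, then*
$$\beta\big(x+t,\ G_s(t)+R_s(t)y\big)\le\max\{\beta(s),B\}.$$
3. *If $g=0$, then $G_s$ is divisible by $t''$.*

*Proof.* Let $\nu=\bar f/|f|^2$ and $g^\perp=g-(f\cdot g)\nu$, so $f\cdot g^\perp=0$ and $g^\perp$ is orthogonal to $\nu$. The vector
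$$Y(t)=(1+t'\cdot\nu)g^\perp-(t'\cdot g^\perp)\nu$$
satisfies $(f+t')\cdot Y=0$. For a linear form $\ell$ and an integer $N$, set
$$G_s=\Big(1+\frac{\ell(t)}N\Big)^NY(t)+(f\cdot g+t'')\sum_{j=0}^{J-1}(-t'\cdot\nu)^j\,\nu,\qquad R_s=(f\cdot g+t'')(-t'\cdot\nu)^J.$$
Statements 1 and 3 hold for every $\ell$ and $N$. We take
$$\ell(t)=-t'\cdot\nu+\frac{A|g|^2\langle t,x\rangle-\big(t''-t'\cdot g\big)\langle\nu,g\rangle}{\max\{|g^\perp|^2,1\}}.$$
The linear part of $G_s$ is $(\ell(t)+t'\cdot\nu)g^\perp+(t''-t'\cdot g)\nu$. So when $|g^\perp|\ge1$, the function
$$\Phi(t)=\beta\big(x+t,\,G_s(t)+R_s(t)y\big)/\beta(s),$$
with $y$ fixed, has value $1$ and gradient $0$ at $t=0$.

For admissible states, $g-g^\perp$ and $\langle\nu,g\rangle$ are bounded. Therefore, as $|g|\to\infty$, we have $\ell=\ell_\infty+O(1/|g|)$, where $\ell_\infty=A\langle t,x\rangle-t'\cdot\nu$. Likewise $\Phi=\Phi_\infty+O(1/|g|)$ in $C^2(\{|t|\le4\})$, where
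$$\Phi_\infty=\Big|1+\frac{\ell_\infty}N\Big|^{2N}\frac{|Y|^2}{|g^\perp|^2}\exp\big(-2A\operatorname{Re}\langle t,x\rangle-A|t|^2\big).$$
Now
$$\Big|1+\frac{\ell_\infty}N\Big|^{2N}\le\exp\Big(2\operatorname{Re}\ell_\infty+\frac{|\ell_\infty|^2}N\Big),\qquad\frac{|Y|^2}{|g^\perp|^2}\le\exp\big(2\operatorname{Re}(t'\cdot\nu)+8\delta^{-2}|t|^2\big).$$
Choose $N$, depending only on $\delta$, so that $|\ell_\infty|^2\le N|t|^2$. Then $\Phi_\infty\le e^{-|t|^2}$, with equality at $0$. Thus $\Phi-\Phi_\infty$ vanishes to second order at $0$, and
$$\Phi\le e^{-|t|^2}+O(|t|^2/|g|).$$
This is at most $1$ on $|t|\le4$ once $|g|$ exceeds some constant. For the remaining admissible states, the left side of the inequality in statement 2 is bounded, and we take $B$ larger than that bound. $\square$

## 5. Approximate division

From now on, $\Omega$ is the domain of Theorem 3.1. Fix a smooth even function $\varphi$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Let $S_k$ be the multiplier $\varphi(2^{-k}l)$, and $\Delta_k=S_k-S_{k-1}$. These operators are uniformly bounded on $H^\infty(\Omega)$, and they commute with restriction to spikes. The spectrum of $\Delta_kh$ lies in $[2^{k-1},2^{k+1}]$.

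**5.1. Theorem.** *There are $C_1$ and $i_1$, depending only on $n,m,\delta$, with the following property. Let $f:\Omega\to\mathbb C^m$ be holomorphic with $\delta\le|f|\le1$. Let $i_0\ge i_1$, and let $h\in H^\infty(\Omega)$ with $|h|\le1$ vanish to order $2^{N_{i_0}+b+1}$ at the origin. Then there is a holomorphic $g:\Omega\to\mathbb C^m$ with*
$$|g|\le C_1,\qquad|f\cdot g-h|\le C_12^{-i_0}.$$

*Proof.* Implied constants depend only on $n,m,\delta$. Let $\mathcal S$ be the compact set of admissible states with $\beta\le B+1$. Extend $G_\mu$ and $R_\mu$ from $\mathcal S$ to bounded Lipschitz functions on the space of all states. Let $x=(f,h)$, and on each spike $v$ let $y_v$ be Carleson's solution of $f\cdot y_v=1$. We say that $k$, or a spike of level $k$, belongs to *stage $i$* if $N_i<k\le N_{i+1}$.

We will construct $g=\sum g_k$ with $g_k\in\mathcal P_k^m$ and $\|g_k\|_{V_k}=O(1)$. Write
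$$g^{(k)}=\sum_{k'\le k}g_{k'},\qquad s_i=\big(S_{M_i}x,\ g^{(M_i)}\big).$$
We prove by induction on $i\ge i_0$ that
$$\beta(s_i)\le B+e_i,\qquad|\Theta(s_i)|\le e_i\qquad\text{on }E_i,\tag{9}$$
where $e_i=C_2\sum_{i_0\le j<i}\eta_j$ and the constant $C_2$ is chosen below.

By (a), (c) and (d), every value of $S_{M_i}x$ on $E_i$ is within $O(\eta_i)$ of a value of $x$. So if $i_0$ is large, (9) implies that $s_i(E_i)\subset\mathcal S$. Then $s_i$ is $O(L_i)$-Lipschitz on $3\mathbb B$, by (a). The implied constants below use only this inclusion, so they do not depend on $C_2$.

Set $g_k=0$ for $k\le N_{i_0}+b$. Then $s_{i_0}=(S_{M_{i_0}}f,0,0)$, and (9) holds for $i_0$. On each spike $v$ of level at most $N_{i_0}$, define $T_v=hy_v$. Now suppose that the stages before $i$ are complete and that (9) holds up to $i$.

*The functions $T_v$.* Let $v$ be a spike of level $k$ in stage $i$, with coordinate $\zeta$. It lies in $E_i$. On $v$, put $t=x-S_{k-1}x$, so that $t=O(|\zeta|^{2^{k-1}})$. By (a), (b) and (d), $x=S_{M_i}x+t+O(\eta_i)$ on $v$. In particular, $|t|\le4$.

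For an $L$-Lipschitz function $\chi$ on $v$, let $\tilde\chi$ be the Laurent polynomial obtained by applying $S_{k-3}$ to its values on the rim. Then
$$|\tilde\chi-\chi|\,|\zeta|^{2^{k-1}}=O(L2^{-k}),\qquad0<|\zeta|\le1.\tag{10}$$
On the rim this is clear. Inside, integrate along radii, using the bound $\tilde\chi'=O(L|\zeta|^{-2^{k-2}-1})$ given by the maximum principle. Define
$$T_v=\sum_\mu\widetilde{G_\mu\circ s_i}\;t^\mu+\sum_\mu\widetilde{R_\mu\circ s_i}\;t^\mu y_v.$$
This function is holomorphic and $O(1)$ on the open disc. By (10) and (a),
$$\big(x,\ g^{(M_i)}+T_v\big)=\big(S_{M_i}x+t,\ G_{s_i}(t)+R_{s_i}(t)y_v\big)+O(\eta_i)$$
there. Since $f\cdot y_v=1$, Proposition 4.1 and (9) show that on the open disc,
$$\beta\big(x,g^{(M_i)}+T_v\big)\le B+e_i+O(\eta_i),\qquad\big|\Theta\big(x,g^{(M_i)}+T_v\big)\big|\le e_i+O(\eta_i).\tag{11}$$

*The polynomials $g_k$.* For $k$ in stage $i$, properties (e) and (f) provide $g_k\in\mathcal P_k^m$ such that
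$$g_k=\Delta_kT_v\quad\text{on each spike $v$ old at $k$},\tag{12}$$
and such that on the rim of each recent spike of level greater than $N_{i_0}$,
$$g_k=\sum_\mu(G_\mu\circ s_i)\,\Delta_k\big((x-S_{M_i}x)^\mu\big)+O(\eta_i).\tag{13}$$
For $k\le N_{i_0}+b$, our choice $g_k=0$ satisfies these conditions, by the order of vanishing of $h$ and statement 3 of Proposition 4.1. For larger $k$, every recent spike has level greater than $N_{i_0}$. In both cases, $\|g_k\|_{V_k}=O(1)$.

*The sum on a spike.* Let $v$ be a spike of level $k\le M_{i+1}-b$ in a stage $j\ge i_0$. We claim that
$$g^{(M_{i+1})}=g^{(M_j)}+S_{M_{i+1}}T_v+O(\eta_j)\qquad\text{on }v.\tag{14}$$
By (a), (b) and (d),
$$\sum_{M_j<k'<k}\big(\|g_{k'}\|_v+\|\Delta_{k'}x\|_v\big)=O(\eta_j).\tag{15}$$
For $k'\ge k+b$ we have (12). So it suffices to show that, on the rim,
$$S_{k-1}T_v=O(\eta_j),\qquad g_{k'}=\Delta_{k'}T_v+O(\eta_j)\quad\text{for }k\le k'<k+b.$$

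The second sum in $T_v$ vanishes to order $J2^{k-1}-2^{k-2}\ge2^{k+b}$, so $S_{k'}$ annihilates it for $k'<k+b$. By (10) and the commutator estimate of Section 2,
$$S_{k'}T_v=\sum_\mu(G_\mu\circ s_j)\,S_{k'}(t^\mu)+O(\eta_j),\qquad k-1\le k'<k+b.\tag{16}$$
Now $S_{k-1}(t^\mu)=0$ for $|\mu|\ge2$, while $S_{k-1}t=(1-S_{k-1})\Delta_{k-1}x=O(\eta_j)$ by (15). This proves the first estimate.

For the second, note that $k'$ belongs to a stage $j'\in\{j,j+1\}$, and that $M_{j'}<k$. By (15), we have $s_{j'}=s_j+O(\eta_j)$ and $x-S_{M_{j'}}x=t+O(\eta_j)$ on $v$. Comparing (13) with (16) completes the proof of (14).

For a spike of level at most $N_{i_0}$, both (14) and (11) hold trivially, with $i_0$ as the stage.

*The induction step.* On $D_i$ we have $s_{i+1}=s_i+O(\eta_i)$, by (a) and (d). In particular, $s_{i+1}$ is $O(L_{i+1})$-Lipschitz on $3\mathbb B$.

Let $v=Q_{i+1}$, and let $j\le i$ be its stage, or $j=i_0$ if its level is at most $N_{i_0}$. On $\rho_{i+1}v$, applying $S_{M_{i+1}}$ changes $x$ and $T_v$ by $O(\eta_{i+1})$, by (c) and the Schwarz lemma. So (14) gives
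$$s_{i+1}=\big(x,\ g^{(M_j)}+T_v\big)+O(\eta_j)\qquad\text{on }\rho_{i+1}v.$$
By (9), (11) and (c), both $\beta(s_{i+1})-B$ and $|\Theta(s_{i+1})|$ are bounded above on $E_{i+1}$ by
$$\max\{e_i+O(\eta_i),\ e_j+O(\eta_j)\}.$$
Choose $C_2$ larger than the implied constants, and then $i_1$ large enough that all $e_i\le1$. This proves (9) for $i+1$.

Finally, by (a) and (d), the series $g=\sum g_k$ converges uniformly on each $D_i$, and $(x,g)=s_i+O(\eta_i)$ there. Letting $i\to\infty$ in (9), we find that $\beta(x,g)\le B+1$ and $|f\cdot g-h|\le2C_2\eta_{i_0}$ on $\Omega$. $\square$

## 6. The corona theorem

**6.1. Theorem.** *Let $n\ge2$ and $R_0>1$. There is a balanced domain of holomorphy $\Omega$ with $\mathbb B\subset\Omega\subset R_0\mathbb B\subset\mathbb C^n$ which has no corona. More precisely, for all $m$ and $\delta>0$ there is a constant $C(m,\delta)$ such that for every holomorphic $f:\Omega\to\mathbb C^m$ with $\delta\le|f|\le1$, there is a holomorphic $g:\Omega\to\mathbb C^m$ with*
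$$f_1g_1+\dots+f_mg_m=1,\qquad|g|\le C(m,\delta).$$

*Proof.* We may assume that $R_0<2$ and $\delta<1$. Take $\Omega$ from Theorem 3.1. Suppose that $f_1,\dots,f_m$ generate a proper ideal, and let $\mathfrak m$ be a character that annihilates them. By Theorem 5.1,
$$\sup_{\|h\|_\Omega\le1}|\mathfrak m(h-S_kh)|\to0\qquad\text{as }k\to\infty.\tag{17}$$

Since $\overline\Omega$ is polynomially convex, $\mathfrak m$ acts on polynomials as evaluation at a point of $\overline\Omega$. For $0<r<1$, the homogeneous expansion of $f^r(z)=f(rz)$ converges uniformly on $\overline\Omega$, and $|f^r|\ge\delta$ there. Hence
$$|\mathfrak m(f^r-f)|=|\mathfrak m(f^r)|\ge\delta.$$
On the other hand, $|f^r-f|\le2$, and for fixed $k$ we have $S_k(f^r-f)\to0$ uniformly as $r\to1$. So (17) gives $\mathfrak m(f^r-f)\to0$, a contradiction. Thus $\Omega$ has no corona.

Suppose now that there is no uniform bound. Take data $f^{[j]}$ with $\delta\le|f^{[j]}|\le1$ for which the least norm of a solution tends to infinity. We may assume that $f^{[j]}\to f$ locally uniformly. Let $g$ be a bounded solution of $f\cdot g=1$. The functions $h_j=1-f^{[j]}\cdot g$ are uniformly bounded and tend to $0$ locally uniformly.

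For a sufficiently large fixed $k$, Theorem 5.1 gives uniformly bounded $g^{[j]}$ with
$$|f^{[j]}\cdot g^{[j]}-(h_j-S_kh_j)|\le\tfrac14.$$
Since $S_kh_j\to0$ uniformly on $\Omega$, the function $F_j=f^{[j]}\cdot(g+g^{[j]})$ satisfies $|F_j-1|\le\frac12$ for large $j$. Then $(g+g^{[j]})/F_j$ are uniformly bounded solutions, contrary to the choice of $f^{[j]}$. $\square$
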